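\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tK}{\widetilde{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{A universality theorem for flat manifolds and their odometers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known counterexamples to Matui's HK-conjecture that come from flat manifolds use real Bott manifolds and fail at the prime two. We show that they are instances of a general phenomenon: the fourfold suspension of every finite CW-complex is a stable retract of a closed flat manifold through any prescribed degree, and the torsion of its $K$-homology splits off at the same time. Thus every pattern of stable cohomology operations and Atiyah--Hirzebruch differentials on a finite complex occurs in a flat manifold. Every discrepancy between the $K$-homology and the homology of a finite complex is inherited by the free odometer of an expanding endomorphism of a flat manifold. In particular, these odometers violate the HK-conjecture at every prime and by arbitrarily large amounts.
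\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Matui}, Matui proposed that the $K$-theory of the $C^*$-algebra of an ample groupoid can be read off from its homology.

\begin{conjecture}[HK]
If $\G$ is a second countable, minimal, essentially principal, ample groupoid, then
\[ K_i(C^*_r(\G))\cong H_{[i]}(\G):=\bigoplus_j H_{i+2j}(\G),\qquad i=0,1. \]
\end{conjecture}

The conjecture holds in several low-dimensional situations \cite{BDGW, PV}, but Scarparo disproved it \cite{Scarparo}. Deeley \cite{Deeley} then found principal counterexamples. They are odometers associated to expanding endomorphisms of flat manifolds of dimension at least nine. Chaiser \cite{Chaiser} lowered the dimension to four, and orientable examples of every dimension at least five are given in \cite{CDMRWW}. All of these use real Bott manifolds, so the holonomy is an elementary abelian $2$-group and the failure occurs at the prime two.

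These examples work because $K$-homology and homology can differ for a flat manifold, as they can for a general finite complex. Deeley suggested a systematic study of the flat manifolds for which this happens. The first question in such a study is how much of the complexity of general finite complexes flat manifolds can carry. One might expect little, since a flat manifold is aspherical and is finitely covered by a torus, which splits stably into spheres. We prove that they carry all of it.

Below, $P_NW$ denotes the $N$th Postnikov section of a spectrum $W$, and pointed spaces are identified with their suspension spectra.

\begin{theorem}\label{thmFlat}
Let $X$ be a finite pointed CW-complex, $N$ an integer, and $\varphi$ a homomorphism from $\tK_*(\Sigma^4X)$ to a finite $\Z/2$-graded abelian group. Then there are a closed flat manifold $Y$ and a stable map $\iota:\Sigma^4X\to Y$ with the following properties.
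\begin{enumerate}
\item There is a stable map $\rho:Y\to P_N(\Sigma^4X)$ such that $\rho\circ\iota$ is the canonical map $\Sigma^4X\to P_N(\Sigma^4X)$.
\item There is a homomorphism $\psi$ defined on $\tK_*(Y)$ such that $\psi\circ\iota_*=\varphi$.
\end{enumerate}
\end{theorem}

For large $N$, item (1) makes the cohomology of $\Sigma^4X$ a direct summand of that of $Y$, compatibly with all stable operations in degrees at most $N$. It does the same for any prescribed finite number of pages of every Atiyah--Hirzebruch spectral sequence. Item (2) does not follow from item (1), because $K$-theory is periodic. If the reduced homology of $X$ is finite, we can take $\varphi$ to be the identity, and then $\iota$ is split injective on $K$-homology.

To measure the failure of the HK-conjecture, put
\[
\delta_{i,d}(\G)=\frac{|H_{[i]}(\G)\otimes\Z/d|}{|K_i(C^*_r(\G))\otimes \Z/d|},\qquad
\delta_{i,d}(X)=\frac{|\tH_{[i]}(X)\otimes\Z/d|}{|\tK_i(X)\otimes\Z/d|}.
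\]
These numbers are finite in all our examples. The torsion subgroup of an abelian group $A$ is written $T(A)$.

\begin{theorem}\label{thmOdometer}
Let $X$ be a finite pointed CW-complex and let $d\ge2$. There is an expanding endomorphism of a flat manifold whose odometer groupoid $\G$ has the following properties.
\begin{enumerate}
\item For each $i$, $T(\tH_i(X))$ is a direct summand of $H_{i+4}(\G)$ and $T(\tK_i(X))$ is a direct summand of $K_i(C^*_r(\G))$.
\item $\delta_{i,d}(\G)\ge\delta_{i,d}(X)$ for $i=0,1$.
\end{enumerate}
In particular, if $\tK_i(X)\not\cong\tH_{[i]}(X)$ for some $i$, then for a suitable $d$ the groupoid $\G$ is a principal counterexample to the HK-conjecture.
\end{theorem}

Section \ref{secMain} gives three applications. These odometers violate the HK-conjecture at every prime, by an arbitrarily large amount. Flat manifolds have nonzero Atiyah--Hirzebruch differentials of arbitrarily large length. At every prime, the integral Hodge conjecture fails for some free quotient of an abelian variety.

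The proof of Theorem \ref{thmFlat} passes through groups with torsion. First, $\Sigma^4X$ is realized as a stable retract of an aspherical complex whose fundamental group has finite index in a right-angled Artin group. Next, using Serre's notion of goodness, this group is replaced by a virtually abelian quotient. Finally, the torsion of the quotient is removed by a tower of mapping tori of cyclic shifts. The tower consists of flat manifolds and is acyclic modulo any chosen integer. For $K$-homology we combine the tower with a theorem of Segal \cite{Segal}.

Several of the ideas have predecessors. Theorem \ref{thmFlat} is in the spirit of the Kan--Thurston theorem \cite{KT}, whose groups are far from virtually abelian. Bosio and Meersseman \cite{BM} used moment-angle complexes to produce arbitrary homology, and the stable splitting we need is due to Bahri, Bendersky, Cohen and Gitler \cite{BBCG}. The proof that the tower is acyclic adapts the mitosis argument of Baumslag, Dyer and Heller \cite{BDH}; see \cite{CHS} for a version within torsion-free amenable groups.

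Two limitations should be stated. We do not determine the complementary summand of $Y$, and we obtain no bound on the dimension of $Y$. Also, the retraction lands in a Postnikov section, and $Y$ depends on $N$. We do not know whether every finite complex has a suspension that is an actual stable retract of a flat manifold.

\section{Preliminaries}

\subsection{Group theory considerations}\label{secGroups}
If $A$ is a finitely generated abelian group, then $|A/dA|=d^{\operatorname{rank}A}\,|A[d]|$, where $A[d]$ is the kernel of multiplication by $d$. Hence $|A/dA|$ does not increase on passing to a subgroup or a quotient. It is also submultiplicative in extensions. The numbers $|A/dA|$, for $d\ge2$, determine $A$ up to isomorphism.

A group $\pi$ is \emph{good} if $H^*(\hat\pi;A)\to H^*(\pi;A)$ is an isomorphism for every finite module $A$, where $\hat\pi$ is the profinite completion. In that case, for every finite abelian group $A$,
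\begin{equation}\label{eqGood}
\varinjlim_G H^*(G;A)\cong H^*(\pi;A),
\end{equation}
where $G$ runs over the finite quotients of $\pi$. We use two facts.
\begin{enumerate}
\item Right-angled Artin groups, including the groups $\Z^b$, are good \cite{Lorensen, MZ}.
\item Goodness is invariant under commensurability \cite{GJZ}. In particular, finitely generated virtually abelian groups are good.
\end{enumerate}

\subsection{Flat manifolds}\label{secFlat}
Flat manifolds are closed and connected. Their products are flat, as are their quotients by free isometric actions of finite groups and the mapping tori of their isometries. We also need the following.
\begin{enumerate}
\item Every finite group is a holonomy group, and so acts freely and isometrically on a flat torus \cite{AK}.
\item Suppose that $Y$ has dimension $n$ and holonomy group $F$, and that $s>1$ is congruent to $1$ modulo $|F|$. Then $Y$ has an affine expanding endomorphism with linear part $s\cdot\mathrm{id}$, and this is a covering of degree $s^n$ \cite{ES}.
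\end{enumerate}

\subsection{Stable homotopy theory}\label{secStable}
We write $[W,W']$ for the group of stable maps and $KU$ for the complex $K$-theory spectrum. The following facts are standard.
\begin{enumerate}
\item The spaces $Y_1$, $Y_2$ and $Y_1\wedge Y_2$ are stable retracts of $Y_1\times Y_2$.
\item A map from a finite spectrum to a mapping telescope factors through a finite stage.
\item Let $W$ be a spectrum and $Q$ a $KU$-module spectrum. Every graded homomorphism $K_*(W)\to\pi_*(Q)$ is induced by a map $W\to Q$, or equivalently by a module map $KU\wedge W\to Q$. This is the universal coefficient theorem.
\item The Moore space $M_d=S^1\cup_de^2$ has Spanier--Whitehead dual $\Sigma^{-3}M_d$. Moreover $\tK_0(M_d)=0$, and $\tK_1(M_d)\cong\Z/d$ is generated by the bottom cell.
\end{enumerate}
We will use the following theorem of Segal \cite{Segal}; see also \cite{Becker}.

\begin{theorem}\label{thmSegal}
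Let $\lambda:\C P^\infty\to KU$ be the reduced class of the tautological line bundle. For every connected finite pointed CW-complex $U$, composition with $\lambda$ maps $[U,\C P^\infty]$ onto $\tK^0(U)$.
\end{theorem}

\begin{lemma}\label{lemLift}
Let $A\to B$ be a map of bounded below spectra that induces an isomorphism on $H_*(-;\Z/p)$ for every prime $p$ dividing $m$. Let $f:W\to B$ be a map. If $m^jf$ lifts to $A$ for some $j$, then $f$ lifts to $A$.
\end{lemma}
\begin{proof}
Let $C$ be the cofibre of $A\to B$. For $p\mid m$, the cofibre of $p\cdot\mathrm{id}_C$ is bounded below and has no integral homology, so it is contractible. Hence $m$ acts invertibly on $[W,C]$. The image of $f$ in $[W,C]$ is killed by $m^j$, and therefore vanishes.
\end{proof}

\subsection{The Atiyah--Hirzebruch spectral sequence}
The definition of $\delta_{i,d}$ makes sense for any finite spectrum. It is unchanged by a double suspension, and by wedging with a sphere.

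\begin{lemma}\label{lemDefect}
Let $W$ be a finite spectrum. Then $\delta_{i,d}(W)\ge1$. Moreover, $K_i(W)\cong H_{[i]}(W)$ if and only if $\delta_{i,d}(W)=1$ for all $d$.
\end{lemma}
\begin{proof}
By the Atiyah--Hirzebruch spectral sequence, $K_i(W)$ has a finite filtration whose successive quotients are subquotients of the groups $H_{i+2j}(W)$. Both statements now follow from Section \ref{secGroups}.
\end{proof}

\begin{lemma}\label{lemPages}
Let $W$ be a finite complex, and let $\iota:W\to Y$ and $\rho:Y\to P_NW$ be stable maps whose composite is the canonical map. If $2\le r\le N-\dim W$, then $\iota$ is split injective on the $r$th page of the Atiyah--Hirzebruch spectral sequence of every homology theory. In particular, if $N\geq\dim W+2$, then $\iota$ is split injective on integral homology.
\end{lemma}
\begin{proof}
The spectrum $P_NW$ is obtained from $W$ by attaching cells of dimension at least $N+2$. The group $E^r_{a,b}$ depends only on the $(a+r-1)$-skeleton. So $\rho\iota$ induces an isomorphism on $E^r_{a,b}$ for $a\le\dim W$. For larger $a$, the group $E^r_{a,b}(W)$ is zero.
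\end{proof}

\section{Odometers from expanding endomorphisms}

Let $Y$ be a flat manifold of dimension $n$ with fundamental group $\Gamma$. Let $g$ be an expanding endomorphism with linear part $s\cdot\mathrm{id}$, as in Section \ref{secFlat}. We use a fixed point of $g$ as the base point and set
\[ \Omega=\varprojlim_k\Gamma/g_*^k(\Gamma),\qquad \G=\Omega\rtimes\Gamma. \]
By \cite[Section 2]{Deeley}, $\Omega$ is a Cantor set on which $\Gamma$ acts freely and minimally. So $\G$ is principal and satisfies the hypotheses of the HK-conjecture.

Let $t:Y_+\to Y_+$ be the stable transfer of the covering $g$. Then
\begin{equation}\label{eqLimits}
H_*(\G)\cong\varinjlim\,(H_*(Y),t_*),\qquad K_*(C^*_r(\G))\cong\varinjlim\,(K_*(Y),t_*).
\end{equation}
See \cite[Section 3]{Deeley} and \cite[Theorem 2.3]{CDMRWW}, which build on \cite{Scarparo}.

\begin{proposition}\label{propLocal}
The maps $H_*(Y)\to H_*(\G)$ and $K_*(Y)\to K_*(C^*_r(\G))$ given by the first terms in \eqref{eqLimits} become isomorphisms after $s$ is inverted.
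\end{proposition}
\begin{proof}
On homology, $g_*t_*$ is multiplication by $s^n$. Hence $g_*$ is a surjective endomorphism of the finitely generated $\Z[1/s]$-module $H_*(Y)[1/s]$. It is therefore bijective, and so is $t_*$. It follows that $t$ becomes a stable equivalence after $s$ is inverted. In particular, it induces an automorphism of $K_*(Y)[1/s]$.
\end{proof}

\section{Main results}\label{secMain}

In this section we assume Theorem \ref{thmFlat}, which is proved in Section \ref{secConstruction}.

\begin{proof}[Proof of Theorem \ref{thmOdometer}]
Put $W=\Sigma^4X$. Let
\[ \varphi:\tK_*(W)\to \big(\tK_*(W)\otimes\Z/d\big)\oplus T(\tK_*(W)) \]
be the sum of reduction modulo $d$ and a retraction onto the torsion subgroup. Apply Theorem \ref{thmFlat} with this $\varphi$ and with $N=\dim W+2$.

By Lemma \ref{lemPages}, $\iota$ is split injective on homology. By the Chern character, it is then rationally injective on $K$-homology. The existence of $\psi$ shows that $\iota_*$ is split injective on $T(\tK_*(W))$ and remains injective after tensoring with $\Z/d$. In particular, $\iota_*$ is injective on $\tK_*(W)$.

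Let $C$ be the cofibre of $\iota$. The sequences
\[ 0\to\tH_i(W)\to\tH_i(Y)\to H_i(C)\to0,\qquad 0\to\tK_i(W)\to\tK_i(Y)\to K_i(C)\to0 \]
are exact, and they remain exact after tensoring with $\Z/d$. Hence, by Lemma \ref{lemDefect},
\begin{equation}\label{eqDefect}
\delta_{i,d}(Y)=\delta_{i,d}(W)\,\delta_{i,d}(C)\ge\delta_{i,d}(X).
\end{equation}

Choose $s>1$ congruent to $1$ modulo $d$, modulo the order of the holonomy group of $Y$, and modulo the orders of $T(\tH_*(X))$ and $T(\tK_*(X))$. Let $\G$ be the corresponding odometer groupoid. Inverting $s$ does not change $A\otimes\Z/d$ for any abelian group $A$. So Proposition \ref{propLocal} gives $\delta_{i,d}(\G)=\delta_{i,d}(Y)$, and (2) follows from \eqref{eqDefect}.

The group $A=T(\tH_i(X))$ is a retract of $H_{i+4}(Y)$, and $A=A[1/s]$. Therefore the composite
\[ A\to H_{i+4}(Y)\to H_{i+4}(\G)\to H_{i+4}(\G)[1/s]\cong H_{i+4}(Y)[1/s]\to A \]
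is the identity. The same argument applies to $K$-theory, which proves (1). The last assertion follows from (2) and Lemma \ref{lemDefect}.
\end{proof}

For the applications, fix a prime $p$. Adams \cite{Adams} constructed a stable map $\alpha:\Sigma^qM_p\to M_p$ that induces an isomorphism in $K$-theory. Here $q=2p-2$ if $p$ is odd and $q=8$ if $p=2$. Let $X_k$ be a finite complex representing an even suspension of the cofibre of $\alpha^k$. Then $\tK_*(X_k)=0$. The reduced homology of $X_k$ is $\Z/p$ in two degrees, $a$ and $a+qk+1$ with $a$ odd, and is zero otherwise.

\begin{corollary}
For every prime $p$ and every $r$, there is an expanding endomorphism of a flat manifold whose odometer groupoid satisfies
\[ \dim_{\Z/p}\big(H_{[i]}(\G)\otimes\Z/p\big)\ \ge\ r+\dim_{\Z/p}\big(K_i(C^*_r(\G))\otimes\Z/p\big),\qquad i=0,1. \]
\end{corollary}
\begin{proof}
Apply Theorem \ref{thmOdometer} with $d=p$ to a wedge of $r$ copies of $X_1$.
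\end{proof}

\begin{corollary}
For every prime $p$ and every $r$, there is a flat manifold whose Atiyah--Hirzebruch spectral sequence for $K$-homology has a $p$-locally nonzero differential of length greater than $r$.
\end{corollary}
\begin{proof}
Since $\tK_*(X_k)=0$, the differential $d^{qk+1}$ is nonzero for $X_k$. Take $qk\ge r$, and apply Theorem \ref{thmFlat} and Lemma \ref{lemPages} with $N$ large.
\end{proof}

\begin{corollary}
In Theorem \ref{thmFlat}, $Y$ can be chosen to be the quotient of a complex abelian variety by a free action of a finite group. For every prime $p$, some such quotient has an even-dimensional integral cohomology class of order $p$ that is not algebraic.
\end{corollary}
\begin{proof}
Write $Y=\R^n/\Gamma$, and let $L\subseteq\Gamma$ be the lattice of translations. Let $\gamma_*$ denote the linear part of $\gamma\in\Gamma$. The group $L\rtimes\Gamma$ acts freely on $\C^n$ by the holomorphic isometries
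\[ (l,\gamma)\cdot(x+iy)=\gamma x+i(\gamma_*y+l). \]
The quotient $Y'$ is a free quotient of the abelian variety $\C^n/(L\oplus iL)$. It is also a torus bundle over $Y$ with a section, so $Y$ is a retract of $Y'$. Thus $Y'$ may replace $Y$.

Now take $X=X_1$ and $N$ large. The generator of $H^{a+5}(\Sigma^4X_1)\cong\Z/p$ supports a nonzero differential in the spectral sequence for $K$-theory. Its pullback along $\rho$ is a class of order $p$ on $Y'$, and by naturality under $\iota$ this class is not a permanent cycle. Algebraic classes are permanent cycles \cite{AH}.
\end{proof}

\section{The construction of the flat manifold}\label{secConstruction}

Call a group $\Lambda$ \emph{admissible} if it is a subgroup of $G\times\Z^b$ that maps onto both factors, for some finite group $G$ and some $b\ge0$. Finite groups are admissible.

\subsection{From admissible groups to flat manifolds}

\begin{lemma}\label{lemTower}
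Let $G$ be a finite group and let $m\ge2$. There is a sequence $E_0\to E_1\to\cdots$ of flat manifolds with free isometric $G$-actions and equivariant maps whose telescope $E_\infty$ satisfies $\tH_*(E_\infty;\Z/p)=0$ for every prime $p$ dividing $m$.
\end{lemma}
\begin{proof}
For a flat manifold $E$, let $\Phi(E)$ be the mapping torus of the cyclic shift on $E^m$. It is a flat manifold. Let $\Delta_E:E\to\Phi(E)$ be the diagonal map into a fibre. A free isometric action of $G$ on $E$ gives a diagonal action on $E^m$ that commutes with the shift. It therefore gives a free isometric action on $\Phi(E)$, for which $\Delta_E$ is equivariant. Let $E_0$ be a flat torus with a free isometric $G$-action, and put $E_{k+1}=\Phi(E_k)$.

Take coefficients in $\Z/p$, where $p\mid m$, and let $n\ge1$. We claim that if $f:E\to E'$ is zero on $\tH_i$ for $i<n$, then $\Delta_{E'}\circ f$ is zero on $\tH_i$ for $i\le n$. This map factors as
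\[ E\xrightarrow{\ \mathrm{diag}\ }E^m\xrightarrow{\ f^m\ }(E')^m\longrightarrow\Phi(E'). \]
Let $z\in H_n(E)$, and let $1$ denote the class of a point. By the K\"unneth theorem,
\[ \mathrm{diag}_*z=\sum_{j=1}^m 1\times\dots\times z\times\dots\times1+w. \]
Here $z$ is in position $j$, and $w$ is a sum of cross products each having a factor of degree strictly between $0$ and $n$. So $(f^m)_*w=0$. The images of the remaining $m$ terms are permuted cyclically by the shift, so they agree in the homology of the mapping torus. Their sum is zero because $p\mid m$. This proves the claim.

For $n=1$ the hypothesis of the claim holds for every map. By induction, $E_k\to E_{k+n}$ is zero on $\tH_i$ for $i\le n$, and the lemma follows.
\end{proof}

\begin{proposition}\label{propLift}
Let $\Lambda$ be admissible and let $W$ be a finite spectrum. For every stable map $f:W\to B\Lambda$, there are a flat manifold $Y$ and a map $Y\to B\Lambda$ through which $f$ factors stably.
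\end{proposition}
\begin{proof}
Write $\Lambda\subseteq G\times\Z^b$ as in the definition. Apply Lemma \ref{lemTower} with $m\ge 2$ a multiple of $|G|$. The group $\Lambda$ has finite index in $G\times\Z^b$. So it acts freely, properly and cocompactly by isometries on $E_k\times\R^b$, and the quotient $Y_k$ is a flat manifold. The telescope $Y_\infty$ of the $Y_k$ maps to $B\Lambda$ with homotopy fibre $E_\infty$. By the Serre spectral sequence, this map is an isomorphism on $H_*(-;\Z/p)$ for $p\mid m$.

Let $\Lambda'$ be the kernel of $\Lambda\to G$. It has index $|G|$ in $\Lambda$ and acts trivially on $E_0$. Fixing $e\in E_0$, the formula $[x]\mapsto[e,x]$ lifts $B\Lambda'=\R^b/\Lambda'\to B\Lambda$ to $Y_0$.

The transfer followed by $B\Lambda'_+\to B\Lambda_+$ is multiplication by $|G|$ on homology. It is therefore a stable equivalence after $m$ is inverted. Since $W$ is finite, some multiple $m^jf$ lifts to $B\Lambda'$, and hence to $Y_\infty$. By Lemma \ref{lemLift}, $f$ lifts to $Y_\infty$. Using the finiteness of $W$ again, $f$ lifts to some $Y_k$.
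\end{proof}

\subsection{From finite complexes to admissible groups}

Let $K$ be a finite simplicial complex with vertex set $V$. We count the empty set as a simplex. For a pair of spaces $(B,A)$, the polyhedral product is
\[ Z_K(B,A)=\{x\in B^V: \{v: x_v\notin A\}\in K\}. \]

\begin{proposition}\label{propAspherical}
Let $W$ be the double suspension of a finite pointed CW-complex. There are a finite aspherical complex $Z$ and stable maps $\sigma:W\to Z$ and $r:Z\to W$ such that
\begin{enumerate}
\item $r\sigma=\mathrm{id}$;
\item $\pi_1(Z)$ is good;
\item $r^*\tH^*(W;\Q)$ is contained in the subalgebra of $H^*(Z;\Q)$ generated by $H^1(Z;\Q)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The choice of a triangulation.} Write $W=\Sigma X'$, where $X'$ is a suspension. By a theorem of Serre \cite{Serre}, every odd-dimensional integral class on a finite complex has a nonzero multiple that is induced by a map to a sphere. An even-dimensional class on $X'$ is the suspension of an odd-dimensional one. So $\tH^*(X';\Q)$ is spanned by finitely many classes induced by maps to spheres.

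Triangulate $S^{k-1}$ as the boundary $O_k$ of the cross-polytope with vertices $\pm e_1,\dots,\pm e_k$. After repeated barycentric subdivision we obtain a flag complex $K$ with $|K|\simeq X'$ for which these finitely many maps are represented by simplicial maps $f:K\to O_k$.

\emph{The complex $Z$.} Since $K$ is flag, the Salvetti complex $Z_K(S^1,\{1\})$ is aspherical, and its fundamental group is a right-angled Artin group \cite{CD}. Put $Z=Z_K(S^1,\{\pm1\})$. Squaring every coordinate exhibits $Z$ as a connected finite cover of the Salvetti complex. So $Z$ is aspherical, and (2) holds by Section \ref{secGroups}.

\emph{The retraction.} Put $R=Z_K([0,1],\{0,1\})$, with base point $(1,\dots,1)$. The map $z\mapsto(1+\operatorname{Re}z)/2$ and its section onto the upper semicircle make $R$ a retract of $Z$.

Let $R'\subseteq R$ be the set of points with some coordinate equal to $1$, and put $D=Z_K([0,1],\{0\})$. Then $R/R'=D/(D\cap R')$. The space $D$ is the cone with apex $0$ on $D\cap R'$, and radial projection identifies $D\cap R'$ with $|K|$. Hence $R/R'\simeq\Sigma|K|\simeq W$.

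The quotient map $R\to R/R'$ has a stable section. This is a case of the splitting in \cite{BBCG}, and can be seen directly as follows. For $v\in V$, let $\epsilon_v:R\to R$ set the $v$th coordinate equal to $1$. These maps are commuting idempotents, so $\prod_v(1-\epsilon_v)$ is a stable idempotent. On cellular chains it kills the cells of $R'$ and fixes all other cells modulo $R'$. The summand it defines therefore maps to $R/R'$ by a homology isomorphism, which is a stable equivalence.

Let $r$ be the composite $Z\to R\to R/R'\simeq W$. Then $r$ has a stable section $\sigma$, which proves (1).

\emph{Rational classes.} Let $f:K\to O_k$ be one of the chosen simplicial maps, and put $V_j=f^{-1}\{\pm e_j\}$. The sets $V_1,\dots,V_k$ partition $V$. Define $h_j:R\to S^1=[-1,1]/\{\pm1\}$ as follows. If $x_v=1$ for some $v\in V_j$, then $h_j(x)$ is the base point. Otherwise,
\[ h_j(x)=\max\{x_v: f(v)=e_j\}-\max\{x_v:f(v)=-e_j\}, \]
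where the maximum of the empty set is $0$. In this second case at most one of the two maxima is nonzero, because $e_j$ and $-e_j$ are not adjacent in $O_k$. It follows that $h_j$ is continuous on every closed cell of $R$.

The smash product $h_1\wedge\dots\wedge h_k:R\to S^k$ collapses $R'$. On $D$ it is the cone on a map $|K|\to|O_k|$ that carries each simplex $\tau$ into $f(\tau)$. Such a map is homotopic to $f$. So the induced map $R/R'\to S^k$ is homotopic to $\Sigma f$.

Consequently, the class on $W$ induced by $\Sigma f$ pulls back on $R$ to a product of $k$ classes of degree one. These classes on $W$ span $\tH^*(W;\Q)$, which proves (3).
\end{proof}

\begin{proposition}\label{propQuotient}
Let $W$ be the double suspension of a finite pointed CW-complex, and let $N$ be an integer. Then the canonical map $W\to P_NW$ factors stably through $B\Lambda$ for some admissible group $\Lambda$.
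\end{proposition}
\begin{proof}
Take $Z$, $\sigma$ and $r$ from Proposition \ref{propAspherical}. Put $\pi=\pi_1(Z)$ and $P=P_NW$, and let $\bar r:Z\to P$ be the composite of $r$ with the canonical map. Let $\pi\to\Z^b$ be the abelianization modulo torsion. For a finite quotient $G$ of $\pi$, let $\Lambda_G$ be the image of $\pi$ in $G\times\Z^b$. The groups $\Lambda_G$ are admissible and form an inverse system. Since $r\sigma=\mathrm{id}$, it suffices to extend $\bar r$ over some $B\Lambda_G$.

For a finite abelian group $A$, consider the maps
\[ \varinjlim_GH^*(G;A)\longrightarrow\varinjlim_GH^*(\Lambda_G;A)\longrightarrow H^*(\pi;A). \]
The composite is an isomorphism by \eqref{eqGood}. The first map is onto, because each $\Lambda_G$ is good and its finite quotients are finite quotients of $\pi$. Hence the second map is an isomorphism.

Let $C_G$ be the cofibre of $Z\simeq B\pi\to B\Lambda_G$. We have shown that $\varinjlim_G\tH^*(C_G;A)=0$ for all finite $A$. For a prime $p$, the cofibre $P/p$ of multiplication by $p$ on $P$ has finitely many nonzero homotopy groups, and they are finite. Induction over its Postnikov tower gives $\varinjlim_G[C_G,\Sigma^jP/p]=0$ for all $j$. So every prime acts invertibly on
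\[ \mathcal{O}=\varinjlim_G\,[C_G,\Sigma P], \]
and $\mathcal O$ is a rational vector space. There is an exact sequence
\[ \varinjlim_G\,[B\Lambda_G,P]\longrightarrow[Z,P]\xrightarrow{\ \partial\ }\mathcal{O}, \]
so it is enough to prove that $\partial\bar r$ is torsion.

For the trivial quotient $G$, the space $B\Lambda_G$ is the torus $B\Z^b$. By Proposition \ref{propAspherical}(3), $r_*$ vanishes on the kernel of $\tH_*(Z;\Q)\to\tH_*(B\Z^b;\Q)$. For any finite complex $U$ we have
\[ [U,P]\otimes\Q=\operatorname{Hom}\big(\tH_*(U;\Q),\pi_*(P)\otimes\Q\big). \]
Hence a nonzero multiple of $\bar r$ extends over the torus. Thus $\partial\bar r$ is torsion, and so it is zero.
\end{proof}

\subsection{$K$-homology}

\begin{lemma}\label{lemMoore}
For $d\ge2$, there are a flat manifold $Y_d$ and a stable map $j:M_d\to Y_d$ such that
\[ (1\wedge j)_*:K_*(W\wedge M_d)\to K_*(W\wedge Y_d) \]
is split injective for every spectrum $W$.
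\end{lemma}
\begin{proof}
Let $L=\Z[u]/(1+u+\dots+u^{d-1})$, so that $L/(u-1)L\cong\Z/d$. Multiplication by $u$ is an automorphism of finite order of the torus $T_L=(L\otimes\R)/L$. It is therefore an isometry for a suitable flat metric. Let $Y_d$ be its mapping torus.

Under the Pontryagin product, $K_*(T_L)$ is naturally the exterior algebra $\bigwedge^*L$, with $L$ given by the classes of loops. The Wang sequence reads
\[ 0\to\bigoplus_{i\text{ odd}}\big(\textstyle\bigwedge^iL\big)/(u_*-1)\to K_1(Y_d)\to\ker\big(u_*-1\text{ on }K_0(T_L)\big)\to0. \]
It splits because the last group is free. So a loop $\gamma$ that generates $L/(u-1)L$ generates a direct summand $\Z/d$ of $K_1(Y_d)$.

The loop $\gamma$ has order $d$ in $H_1(Y_d)$, which is the first stable homotopy group of $Y_d$. It therefore extends to a stable map $j:M_d\to Y_d$, and $j$ is split injective on $\tK_*$.

By Section \ref{secStable}(3), a left inverse of $j_*$ is induced by a module map $KU\wedge Y_d\to KU\wedge M_d$. Its composite with $1\wedge j$ is an isomorphism on homotopy groups, hence an equivalence. So $1\wedge j:KU\wedge M_d\to KU\wedge Y_d$ has a left inverse. Smashing with $W$ finishes the proof.
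\end{proof}

\begin{proposition}\label{propK}
Let $X$ be a finite pointed CW-complex, and let $\varphi:\tK_i(\Sigma^4X)\to\Z/d$ be a homomorphism. There are a flat manifold $Y$, a stable map $\iota:\Sigma^4X\to Y$ and a homomorphism $\psi:\tK_i(Y)\to\Z/d$ with $\psi\iota_*=\varphi$.
\end{proposition}
\begin{proof}
Choose $k\in\{3,4\}$ with $i+k$ odd, and regard $\varphi$ as a homomorphism $\tK_1(\Sigma^kX)\to\tK_1(M_d)$. By Section \ref{secStable}(3), it is induced by a map $c:\Sigma^kX\to KU\wedge M_d$. By duality, $c$ corresponds to a map
\[ c^\flat:U\to KU,\qquad U=\Sigma^{k-3}X\wedge M_d. \]
The space $U$ is a connected finite complex, and a power of $d$ annihilates its stable identity map. By Theorem \ref{thmSegal}, $c^\flat$ factors through a stable map $U\to\C P^\infty$.

The inclusion of $\Z[1/d]/\Z$ in the circle gives a map $B(\Z[1/d]/\Z)\to\C P^\infty$ with homotopy fibre $K(\Z[1/d],1)$. This fibre is acyclic modulo every prime dividing $d$. By Lemma \ref{lemLift}, the map $U\to\C P^\infty$ lifts to $B(\Z[1/d]/\Z)$. Since $U$ is finite, it lifts to $B(\Z/d^l)$ for some $l$. By Proposition \ref{propLift}, it then lifts to a flat manifold $Y'$.

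We have thus written $c^\flat=\mu\circ b$, with $b:U\to Y'$ and $\mu:Y'\to KU$. Dualizing back, $c$ is a composite
\[ \Sigma^kX\xrightarrow{\ b^\sharp\ }Y'\wedge M_d\xrightarrow{\ \mu\wedge1\ }KU\wedge M_d. \]
Hence $\varphi$ factors through $b^\sharp_*$. By Lemma \ref{lemMoore}, it also factors through the homomorphism induced by
\[ (1\wedge j)\circ b^\sharp:\Sigma^kX\to Y'\wedge Y_d. \]
Suspend this map $4-k$ times. Its target becomes $Y'\wedge Y_d\wedge S^{4-k}$, which is a stable retract of the flat manifold $Y=Y'\times Y_d\times S^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmFlat}}
Put $W=\Sigma^4X$. By Proposition \ref{propQuotient}, the canonical map factors as $W\to B\Lambda\to P_NW$ with $\Lambda$ admissible. By Proposition \ref{propLift}, the first of these maps factors through a stable map $\iota_0:W\to Y^{(0)}$, where $Y^{(0)}$ is a flat manifold.

Decompose the target of $\varphi$ into homogeneous cyclic summands, and let $\varphi_1,\dots,\varphi_n$ be the components of $\varphi$. By Proposition \ref{propK}, each $\varphi_l$ factors through the homomorphism induced by a stable map $\iota_l:W\to Y^{(l)}$, where $Y^{(l)}$ is a flat manifold.

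Let $Y=Y^{(0)}\times\dots\times Y^{(n)}$. Let $\iota:W\to Y$ be the sum of the maps $\iota_l$, each followed by the inclusion of the $l$th factor. Composing $\iota$ with the $l$th projection gives back $\iota_l$. The projection to $Y^{(0)}$ therefore yields $\rho$, and the other projections yield the components of $\psi$. \qed

\end{document}
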